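# PRODUCT-FREE SUBSETS OF FINITE SETS IN ARBITRARY GROUPS

Claude

*Autonomous unpublished manuscript*

**Abstract.** *Every set of $n$ non-identity elements of a group has a product-free subset of size at least a constant times $n^{1/2}$, for reasons that have nothing to do with associativity. We show that the exponent can be raised: there is always a product-free subset of size $n^{1/2+c}$, where $c>0$ is an absolute constant and $n$ is large. The main step is a theorem that produces approximate subgroups of intermediate size inside approximate groups. We also show that the exponent cannot exceed $3/4$, even in torsion-free groups.*

## §1. Introduction.

Call a subset of a group *product-free* if it contains no solution of $xy=z$, where $x=y$ is allowed. Suppose that $A$ consists of $n$ non-identity elements of some group, and that the equation has at most $t$ solutions in $A$, where $t\ge 4n$. Then a short argument finds a fairly large product-free subset of $A$. Keep each element of $A$ independently with probability $p=(n/4t)^{1/2}$, and then delete one element from each solution that survives. At most $n$ solutions have $x=y$, and all the others involve three distinct elements. So the expected number of elements left is at least
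$$pn-p^2n-p^3t\ \ge\ \frac{n^{3/2}}{4t^{1/2}}. \tag{1}$$
Since $t$ can be taken to be $n^2$, there is always a product-free subset of size $n^{1/2}/4$.

Let $f(n)$ be the largest integer such that every set of $n$ non-identity elements of every group has a product-free subset of size $f(n)$. General results on independent sets in hypergraphs [8] improve the bound above to a constant times $(n\log n)^{1/2}$, and we know of no better lower bound in the literature. Nothing more can follow from the cancellation laws alone. Indeed, Phelps and Rödl [12] found Steiner triple systems on $n$ points whose independent sets have size $O((n\log n)^{1/2})$, and such a system is the set of non-identity elements of a loop.

Much more is known in special cases. Erdős [5] obtained $n/3$ for sets of integers, and Alon and Kleitman [1] obtained $2n/7$ in every Abelian group. Stonestrom [14] treated sets of small doubling in groups definable in distal structures. When the set is a whole finite group, Babai and Sós [3] obtained the exponent $4/7$, which Kedlaya [7] improved to $11/14$. Their constructions use cosets of a large subgroup, and an arbitrary set need not be related to any finite subgroup. The best upper bound we know of also comes from whole groups: a theorem of Gowers [6] on $\mathrm{PSL}_2(q)$ shows that $f(n)=O(n^{8/9})$ for infinitely many $n$.

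We shall prove that there is an absolute constant $c>0$ such that, for every $\epsilon>0$ and all sufficiently large $n$,
$$n^{1/2+c}\le f(n)\le n^{3/4+\epsilon}.$$
The lower bound shows that groups do better than general Latin squares by a power of $n$. The upper bound shows that Kedlaya's theorem does not extend from groups to their subsets. We do not determine the correct exponent, and our $c$ is very small.

The proof of the lower bound has three stages. By (1) we may assume that $A$ contains at least $n^{2-\delta}$ solutions, so a large part of $A$ lies in a translate of an approximate group $P$. Next, we find an approximate subgroup that is polynomially smaller than $P$ but still of polynomial size. Finally, we take a random union of translates of it, as Kedlaya does with cosets.

The difficulty is in the second stage. The approximation parameter of $P$ is a small power of $|P|$, and in this range no general structure theorem is available. Instead, we intersect $P$ with its conjugates. Either one of these intersections has intermediate size, or $P$ is close to a finite set that is invariant under conjugation. In the second case finite simple groups appear, and we can use two known consequences of their classification.

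Section 2 collects the facts we need about approximate groups. Section 3 contains the second stage, and Section 4 completes the proof of the lower bound. The upper bound, which uses random groups, is in Section 5. We finish with some questions.

## §2. Approximate groups and their intersections.

Throughout the paper, "translate" means "left translate". A subset $U$ of a group is a *$K$-approximate group* if $1\in U=U^{-1}$ and $U^2$ is covered by at most $K$ translates of $U$. It follows that $U^k$ is covered by $K^{k-1}$ translates of $U$. We allow $U$ to be infinite, so in particular every subgroup is a $K$-approximate group for every $K\ge1$.

The next two lemmas are standard (see [15] or [16]). The first is due to Ruzsa.

**Lemma 2.1.** *Let $U$, $V$ and $R$ be finite non-empty subsets of a group.*

*(i) $U$ is covered by at most $|UV|/|V|$ translates of $VV^{-1}$.*

*(ii) $|UV||R|\le|UR^{-1}||RV|$.*

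**Proof.** For (i), take a maximal $F\subset U$ such that the sets $xV$ with $x\in F$ are disjoint. Then $|F||V|\le|UV|$ and $U\subset FVV^{-1}$. For (ii), write each $w\in UV$ as $u_wv_w$. The map $(w,r)\mapsto(u_wr^{-1},rv_w)$ is injective. $\square$

**Lemma 2.2.** *Let $U$ and $V$ be symmetric sets. A set that is covered by $a$ translates of $U$, and also by $b$ translates of $V$, is covered by $ab$ translates of $U^2\cap V^2$.*

**Proof.** If $w\in xU\cap yV$, then $xU\cap yV\subset w(U^2\cap V^2)$. $\square$

When a finite $K$-approximate group $P$ has been fixed, we shall write
$$\sigma(U)=|P^2\cap U^2|$$
for any symmetric set $U$. Lemma 2.2 tells us that if $V$ is covered by $b$ translates of $U$, then
$$|P^k\cap V|\le bK^{k-1}\sigma(U). \tag{2}$$
In particular, if $U$ is also a $K$-approximate group and $S=P^2\cap U^2$, then $S^k\subset P^{2k}\cap U^{2k}$, so
$$|S^k|\le K^{4k-2}|S|. \tag{3}$$

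We shall also need Tao's non-commutative Balog–Szemerédi–Gowers theorem [15, Theorem 5.4].

**Theorem 2.3.** *There is an absolute constant $C_1$ with the following property. Let $A$ be a set of $n$ elements of a group, let $M\ge2$, and suppose that $ab=a'b'$ has at least $n^3/M$ solutions in $A$. Let $K=M^{C_1}$. Then there are a $K$-approximate group $P$ with $|P|\le Kn$ and an element $x$ such that $|A\cap xP|\ge n/K$.*

## §3. Approximate subgroups of intermediate size.

The classification of finite simple groups enters through the following two results. The first is due to Lev [9] and the second to Liebeck and Shalev [10, Theorem 1.1].

**Theorem 3.1.** *A non-trivial finite group $H$ that is not of prime order has a proper subgroup of order at least $|H|^{1/2}$.*

**Theorem 3.2.** *There is an absolute constant $C\ge1$ such that, if $T$ is a non-Abelian finite simple group and $Z\subset T$ is a conjugation-invariant set with $|Z|>1$, then $Z^k=T$ for every integer $k\ge C\log|T|/\log|Z|$.*

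Our aim is an analogue of Theorem 3.1 for approximate groups. We begin by showing that an approximate group that has large intersection with all its conjugates is close to a conjugation-invariant set. The lemma is modelled on the theorem of Schlichting [13] and of Bergman and Lenstra [4], which says that a subgroup uniformly commensurable with its conjugates is commensurable with a normal subgroup.

**Lemma 3.3.** *Let $P$ be a $K$-approximate group of size $N$, let $\Gamma$ be the group it generates, and let $Q\ge K\ge5$. Suppose that $|P^2\cap gP^2g^{-1}|\ge N/Q$ for every $g\in\Gamma$. Then there is a finite symmetric set $X\subset\Gamma$, containing $1$ and invariant under conjugation by $\Gamma$, such that*

*(i) $|X\cap P^2|\ge N/2Q$;*

*(ii) for every $k\ge1$, the set $X^k$ is covered by $Q^{11k}$ translates of $P$.*

**Proof.** Consider the closed convex hull, in $\ell^2(\Gamma)$, of the characteristic functions of the sets $gP^2g^{-1}$. It has a unique element $h$ of least norm. Conjugation acts by isometries that preserve the hull, so $h$ is conjugation-invariant. Like every function in the hull, $h$ takes values in $[0,1]$ and satisfies
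$$h(1)=1,\qquad h(x^{-1})=h(x),\qquad \sum_{x\in P^2}h(x)\ge N/Q.$$
Let $X=\{x:h(x)\ge1/2KQ\}$. This set is finite, symmetric and invariant, and it contains $1$. Since $|P^2|\le KN$, the elements of $P^2\setminus X$ contribute at most $N/2Q$ to the sum above. This proves (i).

For (ii), let $V$ be a conjugate of $P^2$ by an element of $\Gamma$, and let $R=V\cap P^2$. By Lemma 2.1(ii),
$$|VP|\le\frac{|VR^{-1}||RP|}{|R|}\le\frac{|P^4||P^3|}{N/Q}\le K^5QN.$$
Since $X$ is finite, there is a finite convex combination $\sum_i\lambda_i1_{V_i}$ of characteristic functions of such conjugates that is at least $1/4KQ$ everywhere on $X$. Then $\sum_i\lambda_i1_{V_iP}$ is at least $1/4KQ$ everywhere on $XP$. Summing over $\Gamma$, we find that
$$|XP|\le4K^6Q^2N\le Q^9N.$$
By Lemma 2.1(i), $X$ is covered by $Q^9$ translates of $P^2$. Hence $X\subset FP$ for some set $F$ of size at most $Q^{10}$.

Invariance gives $PX=XP$. Therefore $X^k\subset FPX^{k-1}=FX^{k-1}P$, and by induction $X^k\subset F^kP^k$. This last set is covered by $Q^{10k}K^{k-1}$ translates of $P$, which proves (ii). $\square$

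We are now ready for the main result of the section.

**Theorem 3.4.** *For every $0<\epsilon\le1/4$ there exists $\theta>0$ with the following property. If $P$ is a $K$-approximate group of size $N$ and $5\le K\le N^\theta$, then there is a $K$-approximate group $U$ in the same ambient group such that*
$$N^{1/2-\epsilon}\le|P^2\cap U^2|\le N^{1-\theta}.$$

**Proof.** Let $\theta=\epsilon/1000C$, where $C$ is the constant in Theorem 3.2, and let $Q=N^\theta$. Suppose that there is no such $U$. Then every $K$-approximate group $U$ is either *small*, meaning that $\sigma(U)<N^{1/2-\epsilon}$, or *large*, meaning that $\sigma(U)>N/Q$. Since $N^{1-\epsilon/2}\le N/Q$, the following principle holds for any two $K$-approximate groups $U$ and $V$.

$(*)$ *If $U$ is small and $\sigma(V)\le N^{(1+\epsilon)/2}\sigma(U)$, then $V$ is small.*

Let $\Gamma$ be the group generated by $P$. We claim first that $gPg^{-1}$ is large for every $g\in\Gamma$. This is true when $g=1$. Let $g\in\Gamma$ and $a\in P$, and put $U=(ag)P(ag)^{-1}$. Conjugating by $a$ and using (2), we obtain
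$$\sigma(gPg^{-1})=|aP^2a^{-1}\cap U^2|\le|P^4\cap U^2|\le K^4\sigma(U).$$
By $(*)$, if $gPg^{-1}$ is large then so is $U$. The claim follows by induction on the length of $g$ as a word in $P$.

We may therefore take $X$ as in Lemma 3.3. Let $L$ be the group generated by $X$. Then $\sigma(L)\ge N/2Q$, so $L$ is not small and must be large. The trivial subgroup is small.

The group $L$ acts by conjugation on the finite set $X$, and the kernel of this action is the centre of $L$. So the centre has finite index in the finitely generated group $L$, and is therefore a finitely generated Abelian group. It follows that $L$ has a finite subnormal series in which every factor is either cyclic or a non-Abelian finite simple group. Somewhere in this series there are consecutive terms $H'\triangleleft H$ with $H$ large and $H'$ small. Let $T=H/H'$ and let $\pi:H\to T$ be the quotient map.

Suppose first that $T$ is cyclic, with generator $\tau$. For $t=0,1,2,\dots$ let
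$$U_t=\pi^{-1}\{\tau^j:|j|\le t\}.$$
Each $U_t$ is a $3$-approximate group, and $U_{t+1}^2=U_{2t+2}$ is covered by five translates of $U_t$. By (2), $\sigma(U_{t+1})\le5K\sigma(U_t)$. Since $U_0=H'$ is small, $(*)$ implies that every $U_t$ is small. But $P^2$ is finite, so $\sigma(U_t)=\sigma(H)$ when $t$ is large enough. This is a contradiction.

Now suppose that $T$ is a non-Abelian finite simple group. We shall show that $T$ is not much bigger than $P$. Let $Y=X^4\cap H$, which is invariant under conjugation by $H$.

Apply Lemma 2.1(i) to the sets $P^2$ and $X\cap P^2$. It shows that $P^2$ is covered by at most $2Q|P^4|/N\le Q^5$ translates of $X^2$. By Lemma 2.2, $P^2\cap H$ is covered by $Q^5$ translates of $Y$. Since $H$ is large, $|Y|\ge N/Q^6$.

If two elements $y,y'$ of $Y$ have the same image in $T$, then $y^{-1}y'\in X^8\cap H'$. By Lemmas 3.3(ii) and 2.2, the set $X^8\cap H'$ has size at most $Q^{88}\sigma(H')$. Since $H'$ is small,
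$$|\pi(Y)|\ge N^{1/2+\epsilon}/Q^{94}\ge N^{1/2}.$$
Theorem 3.2 now gives $\pi(Y)^k=T$ for some $k\le1+2C\log|T|/\log N$. Using Lemma 3.3(ii) again, we deduce that
$$|T|\le|X^{4k}|\le Q^{44k}N\le N^{1+44\theta}|T|^{88C\theta}.$$
By our choice of $\theta$, it follows that $|T|\le N^{1+\epsilon/2}$.

Starting from $T$, apply Theorem 3.1 repeatedly until a subgroup of prime order $p$ is reached, and then pass to the trivial subgroup. We have $p^2\le|T|$, since otherwise Sylow's theorem would give $T$ a normal subgroup of order $p$. So every index in this chain is at most $|T|^{1/2}\le N^{1/2+\epsilon/4}$. Let
$$H=H_0>H_1>\dots>H_r=H'$$
be the inverse images of the subgroups in the chain. By (2),
$$\sigma(H_i)\le KN^{1/2+\epsilon/4}\sigma(H_{i+1})\le N^{(1+\epsilon)/2}\sigma(H_{i+1}).$$
Since $H_r$ is small, $(*)$ implies that $H_0$ is small. This is again a contradiction, and the theorem is proved. $\square$

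If the ambient group is torsion-free, then $L$ is Abelian, because by Schur's theorem its commutator subgroup is finite. So in that case the classification is not needed.

## §4. Finding a large product-free subset.

The next lemma adapts Kedlaya's construction [7], with pieces of translates of a set $W$ playing the part of cosets.

**Lemma 4.1.** *Let $W$ be a finite symmetric set containing $1$, and let $w\ge|W^3|$. Let $B$ be a finite set that is disjoint from $W^2$, with $|B|\ge16w$. Suppose that $B$ is partitioned into cells of size $s$, each contained in a translate of $W$. Then $B$ has a product-free subset of size at least $(s/4)(|B|/w)^{1/2}$.*

**Proof.** Let the cells be $B_1,\dots,B_r$, with $B_i\subset a_iW$. Define a *conflict* to be a triple $(x,j,l)$ such that $x\in B$ and $xB_j\cap B_l\ne\emptyset$. Given a conflict, write $i$ for the index of the cell that contains $x$. We make three observations.

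First, $l\ne i$. Otherwise some element of $B_j$ would belong to $B_i^{-1}B_i\subset W^2$.

Secondly, for given $x$ and $j$ there are at most $w/s$ choices of $l$. Indeed, if $z\in xB_j\cap B_l$, then $B_l\subset zW^2\subset xa_jW^3$.

Thirdly, at most $rw=|B|w/s$ conflicts have $j=l$, since in that case $x\in a_jW^2a_j^{-1}$.

Now choose each cell independently with probability $p=s/(2(|B|w)^{1/2})$, which is less than $1$ because $s\le w\le|B|$. From the union of the chosen cells, delete every $x$ that belongs to a conflict $(x,j,l)$ for which $B_j$ and $B_l$ were both chosen. What remains is product-free.

There are at most $|B|rw/s$ conflicts with $i$, $j$ and $l$ distinct. There are at most $|B|w/s$ with $j=i$, and at most $|B|w/s$ with $j=l$. Therefore the expected size of the remaining set is at least
$$p|B|\left(1-\frac{p^2|B|w}{s^2}-\frac{2pw}{s}\right)=p|B|\left(\frac34-\Big(\frac w{|B|}\Big)^{1/2}\right)\ge\frac{p|B|}2,$$
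which is the stated bound. $\square$

This lets us deal with sets in which $xy=z$ has almost as many solutions as possible.

**Theorem 4.2.** *For every $\epsilon>0$ there exists $\delta>0$ such that the following holds for all sufficiently large $n$. If $A$ is a set of $n$ elements of a group and $xy=z$ has at least $n^{2-\delta}$ solutions in $A$, then $A$ has a product-free subset of size at least $n^{3/4-\epsilon}$.*

**Proof.** We may assume that $\epsilon\le1/4$. Let $\theta$ be given by Theorem 3.4.

By the Cauchy–Schwarz inequality, $ab=a'b'$ has at least $n^{3-2\delta}$ solutions in $A$. Let $K=n^{2C_1\delta}$, which is at least $5$ when $n$ is large. Theorem 2.3 gives us a $K$-approximate group $P$, of size $N$ say, and a set $A_0=A\cap xP$ such that
$$n/K\le N\le Kn\qquad\text{and}\qquad|A_0|\ge N/K^2.$$
Choose $\delta$ small enough that $K^{100}\le(n/K)^\theta$ and $K^{19}\le n^{\epsilon/2}$.

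By Theorem 3.4 there is a $K$-approximate group $U$ such that $S=P^2\cap U^2$ satisfies
$$N^{1/2-\epsilon}\le|S|\le N/K^{100}.$$
Let $W=S^2$ and $w=K^{22}|S|$. Then $|W^3|\le w$ by (3), and $w\le N/K^{78}$.

Since $PS\subset P^3$, Lemma 2.1(i) shows that $P$, and hence $A_0$, is covered by at most $K^2N/|S|$ translates of $W$. Remove the elements of $W^2$ from $A_0$, and partition the rest into at most $K^2N/|S|$ parts, each contained in a translate of $W$. Cut each part into cells of size $s=\lceil|S|/4K^4\rceil$, discarding at most $s-1$ elements from each part.

The first removal costs at most $w\le|A_0|/4$ elements, and the second costs at most $N/4K^2\le|A_0|/4$. So the union $B$ of the cells has size at least $N/2K^2$, which is more than $16w$. By Lemma 4.1, $B$ has a product-free subset of size at least
$$\frac{|S|}{16K^4}\left(\frac N{2K^{24}|S|}\right)^{1/2}\ge\frac{(N|S|)^{1/2}}{K^{18}}\ge\frac{n^{3/4-\epsilon/2}}{K^{19}}\ge n^{3/4-\epsilon}.\qquad\square$$

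The lower bound promised in the introduction follows at once.

**Theorem 4.3.** *There is an absolute constant $c>0$ such that, for all sufficiently large $n$, every set of $n$ non-identity elements of any group has a product-free subset of size at least $n^{1/2+c}$.*

**Proof.** Let $\delta\le1/4$ be given by Theorem 4.2 with $\epsilon=1/8$. If the set contains at least $n^{2-\delta}$ solutions of $xy=z$, then it has a product-free subset of size $n^{5/8}$. Otherwise, (1) gives one of size $n^{1/2+\delta/2}/4$. So we may take $c=\delta/3$. $\square$

## §5. Sets with no large product-free subset.

For the upper bound we impose random relations of length three on a set of generators. Fix $0<\eta<1/2$ and let $p=m^{-3/2-\eta}$. Let $G$ be the group with $m$ generators in which each cyclically reduced word of length three is taken as a relator independently with probability $p$. This is the triangular model of Żuk [17], at density $1/2-\eta/3$.

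We use the following known result, which goes back to Żuk [17] and Ollivier [11]. For the model with independent relators, see [2].

**Theorem 5.1.** *There is a constant $\kappa$, depending only on $\eta$, such that the following holds with probability tending to $1$ as $m\to\infty$. The group $G$ is torsion-free and hyperbolic, and every word of length $\ell$ that is trivial in $G$ bounds a van Kampen diagram with at most $\kappa\ell$ faces.*

Call a generator *bad* if it is equal in $G$ to the identity or to another generator. At this density there may be bad generators, so we must check that there are not many. The proof is Ollivier's method of counting diagrams [11], with one boundary letter held fixed.

**Lemma 5.2.** *With probability tending to $1$, at most half of the generators are bad.*

**Proof.** Fix a generator $s$. By Markov's inequality, it is enough to show that the probability that $s$ is bad and the conclusion of Theorem 5.1 holds is $O(m^{-\eta})$.

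In that event, either $s$ or a word $st^{-1}$, with $t$ another generator, bounds a diagram with at most $2\kappa$ faces. Take such a diagram with as few faces as possible. Let it have $F\ge1$ faces and boundary length $\ell\le2$. No generator occurs twice in the boundary word, so each boundary edge lies on exactly one face. Hence there are $(3F-\ell)/2$ interior edges.

Let $w_1,\dots,w_r$ be the distinct relators that occur, and suppose that $w_i$ labels $n_i$ faces, where $n_1\ge\dots\ge n_r$. Give a side of a face the *mark* $(i,a)$ if it carries the $a$th letter of $w_i$. By the *type* of the diagram we mean the underlying complex, together with the marks, the direction in which each face is read, and the position and direction of $s$ on the boundary. The number of possible types is bounded in terms of $\kappa$, so we may fix one.

The two sides that meet along an interior edge have different marks. Otherwise, either some letter would be equal to its own inverse in the free group, or the two faces would be mirror images and could be cancelled, contradicting minimality.

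At each interior edge, call the side with the lexicographically larger mark *forced*. Call the side that lies on the boundary edge labelled $s$ forced as well. The number of forced sides is then
$$(3F-\ell)/2+1\ge3F/2.$$
Let $d_i$ be the number of $a$ such that $(i,a)$ is the mark of a forced side. Each mark $(i,a)$ occurs $n_i$ times, and $F=\sum_in_i$. Therefore $\sum_in_i(d_i-3/2)\ge0$. Since the $n_i$ are positive and non-increasing, summation by parts shows that
$$d_1+\dots+d_j\ge3j/2$$
for some $j\ge1$, which depends only on the type.

Now choose the letters of $w_1,\dots,w_j$ in order. A letter whose mark belongs to a forced side is determined by $s$ or by an earlier letter. So at most $(2m)^{3j/2}$ sequences of distinct words $w_1,\dots,w_j$ are compatible with the type. Each of them consists of relators with probability $p^j$. The probability that the type occurs is therefore at most $(2^{3/2}m^{-\eta})^j=O(m^{-\eta})$. $\square$

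**Theorem 5.3.** *For every $\epsilon>0$ and all sufficiently large $n$, there is a torsion-free hyperbolic group containing a set of $n$ non-identity elements that has no product-free subset of size greater than $n^{3/4+\epsilon}$.*

**Proof.** We may assume that $\epsilon<1/4$. Take $\eta=\epsilon/2$ and $m=2n$, and let $k=\lceil m^{3/4+\eta}\rceil$.

A given set of $k$ generators contains $k(k-1)(k-2)$ ordered triples $(x,y,z)$ of distinct elements. For each of them, $xyz^{-1}$ is a relator with probability $p$, independently. So the probability that some set of $k$ generators supports no such relator is at most
$$m^k\exp\big(-pk(k-1)(k-2)\big).$$
This tends to $0$, since $p(k-1)(k-2)\ge m^\eta/2$ for large $m$.

Choose $G$ so that every set of $k$ generators supports such a relator and the conclusions of Theorem 5.1 and Lemma 5.2 hold. Let $A$ consist of $n$ generators that are not bad. They are distinct non-identity elements of $G$, and any $k$ of them contain a solution of $xy=z$. Since $k\le n^{3/4+\epsilon}$ for large $n$, the result follows. $\square$

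## §6. Open questions.

The most obvious problem is to close the gap between Theorems 4.3 and 5.3.

**Question 6.1.** *Is $f(n)=n^{3/4+o(1)}$?*

The lower bound $n^{3/4-o(1)}$ holds at both ends of the range. It follows from (1) if the set contains at most $n^{3/2}$ solutions of $xy=z$, and from Theorem 4.2 if it contains $n^{2-o(1)}$ solutions. For a set with, say, $n^{7/4}$ solutions, Theorem 2.3 gives no information and we have nothing better than (1).

The groups in Theorem 5.3 are infinite, and the proof does not provide finite quotients in which the elements of $A$ remain distinct.

**Question 6.2.** *Are there sets of $n$ non-identity elements in finite groups whose product-free subsets all have size at most $n^{3/4+o(1)}$?*

Such sets would have to be far from whole groups, by Kedlaya's theorem.

Finally, our proof of Theorem 4.3 depends on the classification of finite simple groups, through Theorems 3.1 and 3.2, although no finite group appears in the statement.

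**Question 6.3.** *Can Theorem 4.3 be proved without the classification?*

## References.

[1] N. Alon and D. J. Kleitman, *Sum-free subsets*, in A Tribute to Paul Erdős, Cambridge University Press, 1990, 13–26.

[2] S. Antoniuk, T. Łuczak and J. Świątkowski, *Random triangular groups at density 1/3*, Compos. Math. **151** (2015), 167–178.

[3] L. Babai and V. T. Sós, *Sidon sets in groups and induced subgraphs of Cayley graphs*, European J. Combin. **6** (1985), 101–114.

[4] G. M. Bergman and H. W. Lenstra, Jr., *Subgroups close to normal subgroups*, J. Algebra **127** (1989), 80–97.

[5] P. Erdős, *Extremal problems in number theory*, Proc. Sympos. Pure Math. **8** (1965), 181–189.

[6] W. T. Gowers, *Quasirandom groups*, Combin. Probab. Comput. **17** (2008), 363–387.

[7] K. S. Kedlaya, *Large product-free subsets of finite groups*, J. Combin. Theory Ser. A **77** (1997), 339–343.

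[8] A. Kostochka, D. Mubayi and J. Verstraëte, *On independent sets in hypergraphs*, Random Structures Algorithms **44** (2014), 224–239.

[9] A. Lev, *On large subgroups of finite groups*, J. Algebra **152** (1992), 434–438.

[10] M. W. Liebeck and A. Shalev, *Diameters of finite simple groups: sharp bounds and applications*, Ann. of Math. **154** (2001), 383–406.

[11] Y. Ollivier, *Sharp phase transition theorems for hyperbolicity of random groups*, Geom. Funct. Anal. **14** (2004), 595–679.

[12] K. T. Phelps and V. Rödl, *Steiner triple systems with minimum independence number*, Ars Combin. **21** (1986), 167–172.

[13] G. Schlichting, *Operationen mit periodischen Stabilisatoren*, Arch. Math. **34** (1980), 97–99.

[14] A. Stonestrom, *Product-free sets in approximate subgroups of distal groups*, preprint, 2023.

[15] T. Tao, *Product set estimates for non-commutative groups*, Combinatorica **28** (2008), 547–594.

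[16] M. C. H. Tointon, Introduction to Approximate Groups, London Mathematical Society Student Texts 94, Cambridge University Press, 2020.

[17] A. Żuk, *Property (T) and Kazhdan constants for discrete groups*, Geom. Funct. Anal. **13** (2003), 643–670.
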